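# Automorphisms of positive entropy on blow-ups of projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge 3$, we construct an automorphism of positive entropy on a manifold obtained from $\mathbb P^k$ by blow-ups with smooth centres. For $k=3$ this answers a question of Bedford. Centres of codimension 2 are indispensable: up to finite index, blow-ups in codimension at least 3 create no automorphisms. On any blow-up of a Fano manifold of dimension $k$, commutative groups of positive entropy have rank at most $k/2$, and this bound is optimal. If $k$ is odd, every automorphism of positive entropy of such a blow-up has an imprimitive iterate.

## 1. Introduction

An automorphism of a compact Kähler manifold has positive entropy exactly when it has an eigenvalue larger than 1 on $H^{1,1}$, by theorems of Gromov and Yomdin [8, 19]. Projective space has no such automorphism, but suitable blow-ups of the plane do; see Bedford–Kim [2] and McMullen [14].

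Here a *blow-up of $V_0$* means a manifold obtained from $V_0$ by a finite sequence of blow-ups along smooth connected centres. Bedford asked in 2011 whether some blow-up of $\mathbb P^3$ has an automorphism of positive entropy; see Truong [16], Oguiso [15] and Lesieutre [11].

The results we know of on this question are all restrictions. Truong [16] excluded many configurations of centres in $\mathbb P^3$. Bayraktar and Cantat [1] excluded positive entropy on blow-ups of $\mathbb P^k$ whose centres have dimension less than $(k-2)/2$. Lesieutre and Litt [12] treated centres of codimension at least 3 under an additional hypothesis on the nef cone of the exceptional divisor. Lesieutre [11] proved that an example in dimension 3 must be imprimitive.

Recall that $f$ is *imprimitive* if it permutes the fibres of a rational fibration $V\dashrightarrow B$ with $0<\dim B<\dim V$. A group is *of positive entropy* if all its elements other than the identity have positive entropy. We prove the following.

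**Main theorem.** *Let $k\ge3$.*

1. *There is a blow-up of $\mathbb P^k$, with centres of codimension 2, which has an automorphism of positive entropy.*

*Let now $V$ be any blow-up of $\mathbb P^k$, or more generally of a Fano manifold of dimension $k$.*

2. *If all the centres have codimension at least 3, then $\mathrm{Aut}(V)$ has finitely many connected components. In particular, every automorphism has zero entropy.*
3. *Every commutative subgroup of $\mathrm{Aut}(V)$ of positive entropy has rank at most $k/2$.*
4. *If $k$ is odd, every automorphism of $V$ of positive entropy has an imprimitive iterate.*

The first assertion is a short construction with classical elementary transformations. The others come from the method by which Dinh and Sibony [6] bounded the rank by $k-1$ on an arbitrary compact Kähler manifold: decompose the cohomology under a commutative group, and use the Hodge–Riemann theorem to control products of eigenclasses. We apply this method to an exceptional divisor. If the group moves it, the intersection form acquires a Lorentzian symmetry. This forces the characters of Dinh and Sibony to occur in opposite pairs.

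Assertions 2 and 4 follow from statements over a general base (Theorems 4.1 and 4.4). The latter extends Lesieutre's theorem, for iterates, from dimension 3 to all odd dimensions. The bound in assertion 3 is attained in every dimension (Example 4.7).

## 2. Action on cohomology

Let $V$ be a compact Kähler manifold of dimension $k\ge2$ with a Kähler class $\omega$. A class is *nef* if it lies in the closure of the Kähler cone. On nef classes, $\|c\|:=\int c\,\omega^{k-1}$ is comparable to a norm. A non-zero product of $p$ nef classes has positive intersection with $\omega^{k-p}$.

The dynamical degree $d_p(f)$ of an automorphism $f$ is the spectral radius of $f^*$ on $H^{p,p}$. We have
$$d_1(f)=\lim\|f^{n*}\omega\|^{1/n},\qquad d_p(f)\le d_1(f)^p,\qquad d_p(f^{-1})=d_{k-p}(f).$$
On projective manifolds these degrees are invariant under birational conjugacy [7].

**Theorem 2.1 (Hodge–Riemann).** *For a Kähler class $x$, the form $H_x(v,w):=\int vw\,x^{k-2}$ is negative definite on $\{v\in H^{1,1}(V,\mathbb R):\int v\,x^{k-1}=0\}$. In particular, it is non-degenerate on every real subspace containing $x$.*

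The next result is [6, Lemme 4.1, Corollaire 3.2, Lemme 4.3], in the numbering of the preprint. Part (b) rests on Gromov's mixed version of Theorem 2.1.

**Lemma 2.2 (Dinh–Sibony).** *(a) If a commutative group of automorphisms contains an element $g$ of positive entropy, it has a non-zero nef common eigenvector $c$ with $g^*c=d_1(g)c$.*

*(b) Let $c,c'$ be nef and let $\Theta$ be a product of at most $k-2$ nef classes. Suppose that $\Theta c$ and $\Theta c'$ are non-zero eigenvectors of an automorphism, with distinct positive eigenvalues. Then $\Theta cc'\neq0$.*

**Corollary 2.3.** *Let $c_1,\dots,c_n$ be non-zero nef classes with $g^*c_i=e^{\tau_i(g)}c_i$ for all $g$ in a group of automorphisms, where the $\tau_i$ are pairwise distinct. If $c_i^{a_i}\ne0$ for each $i$ and $\sum a_i\le k$, then $\prod c_i^{a_i}\neq0$. Moreover $n\le k$.*

*Proof —* We use induction on $\sum a_i$. If $a_i,a_j>0$ with $i\neq j$, remove one factor $c_i$ and one factor $c_j$ from the product, and apply Lemma 2.2(b).

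Automorphisms act trivially on $H^{k,k}$, so any $k$ of the $\tau_i$ have sum zero. If $n>k$, two of them would be equal. □

When $V$ is projective, put $W:=\mathrm{NS}(V)\otimes\mathbb C$, with its rational and real structures. Let $K\in W$ be the canonical class and put $P(x):=\int x^k$. We write $\partial_v$ for differentiation in the direction $v\in W$. The Hessian of $P$ at $x$ is $k(k-1)H_x$, so $v\mapsto\partial_vP$ is injective by Theorem 2.1.

Call an algebraic torus $T\subset GL(W)$ *admissible* if it is defined over $\mathbb Q$, preserves $P$ and $K$, and has no non-trivial character defined over $\mathbb Q$. It need not come from automorphisms of $V$. This freedom will let us pass through blow-downs which are not equivariant.

**Lemma 2.4.** *A commutative group of automorphisms has a subgroup of finite index whose Zariski closure in $GL(W)$ is $T\times U$, with $T$ admissible and $U$ unipotent.*

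*Proof —* Pass to a subgroup whose closure is connected. This closure is commutative and defined over $\mathbb Q$, so it is the product of a torus $T$ and a unipotent group, both defined over $\mathbb Q$ [4].

Let $\chi$ be a character of $T$ defined over $\mathbb Q$. Its value at the semisimple part of $g^*$ is rational. It is also a product of powers of eigenvalues of $g^*$, which are algebraic units. So it is $\pm1$. Density and connectedness give $\chi=1$. □

We let $T$ act on polynomials by $(tF)(x)=F(t^{-1}x)$, and we write weights additively. A linear form of weight $\alpha$ vanishes on vectors of weight different from $-\alpha$. For admissible $T$, two facts will be used:

- every $T$-stable line defined over $\mathbb Q$ has weight 0;
- the Galois conjugates of any weight have sum 0.

## 3. Exceptional divisors

Let $\pi:V\to V'$ be the blow-up of a compact Kähler manifold along a smooth connected centre $Z$ of codimension $c\geq 2$. Let $E$ be the exceptional divisor. Let $\ell$ be the linear form given by a line in a fibre of $E\to Z$. Then
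$$\ker\ell=\pi^*H^{1,1}(V'),\qquad \ell(E)=-1,\qquad \ell(K)=1-c\neq0 .$$

An automorphism $f$ *descends* to $V'$ if $\pi\circ f=g\circ\pi$ for an automorphism $g$ of $V'$. This happens as soon as $f^*$ preserves $\ker\ell$. Indeed, for a Kähler class $\omega'$ on $V'$, the class $f^*\pi^*\omega'$ then vanishes on the lines in the fibres of $\pi$. So $\pi\circ f$ contracts these fibres and factors through $\pi$. The same holds for $f^{-1}$.

**Proposition 3.1.** *If $c\ge3$, a subgroup of $\mathrm{Aut}(V)$ of index at most $(k-2)h^{1,1}(V)$ descends to $V'$.*

*Proof —* Let $\Delta(x)$ be the determinant of $H_x$ on $H^{1,1}(V,\mathbb R)$. By Theorem 2.1 it is a non-zero polynomial of degree $(k-2)h^{1,1}(V)$. Automorphisms preserve it up to a scalar.

If $x\in\ker\ell$, then $E\,x^{k-2}=0$, because $\dim Z\le k-3$. So $\ell$ divides $\Delta$. The group $\mathrm{Aut}(V)$ permutes the linear factors of $\Delta$, and the stabiliser of $\ker\ell$ descends. □

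The use of the failure of the hard Lefschetz theorem to detect a contraction goes back to Wiśniewski [17]. See Hu–Xiao [10] for divisors killed by products of nef classes.

For the rest of this section $V'$ is projective and $c\ge2$ is arbitrary. We restrict $\ell$ to $W$ and identify $W':=\ker\ell$ with $\mathrm{NS}(V')\otimes\mathbb C$. Since $\dim Z\le k-2$, we have $\int E\,x^{k-1}=0$ for $x\in W'$. Hence
$$\partial_EP=\ell\,Q \tag{1}$$
for a polynomial $Q$ with rational coefficients, which is positive on ample classes. Fix an admissible torus $T$.

**Lemma 3.2.** *If $T$ preserves the line $\mathbb C\ell$, then it fixes $\ell$ and $E$, and its restriction to $W'$ is admissible for $V'$.*

*Proof —* The line is rational, so $\ell$ is fixed. For $t\in T$, the class $D:=tE-E$ therefore lies in $W'$. By (1), $\partial_DP$ vanishes on $W'$. As $P|_{W'}$ is the intersection polynomial of $V'$, we get $D=0$. Finally, $T$ fixes $\pi^*K_{V'}=K-(c-1)E$. □

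The opposite case is the main step.

**Proposition 3.3.** *Suppose that $T$ does not preserve $\mathbb C\ell$. Then $Q$ is $T$-invariant, and there is a rational $T$-stable decomposition $W=N\oplus W_1$ with the following properties.*

*(a) The weights of $N$ are non-zero, and $N$ carries a non-degenerate $T$-invariant rational quadratic form with at most one positive square.*

*(b) The torus $T':=\{\mathrm{id}_N\oplus t|_{W_1}:t\in T\}$ is admissible and fixes $\ell$.*

*Proof —* Write $\ell=\sum_{\alpha\in A}\ell_\alpha$, $E=\sum_{\beta\in B}E_\beta$ and $Q=\sum_{\gamma\in C}Q_\gamma$ as sums of non-zero weight components. Applying $t\in T$ to (1) gives
$$\partial_{tE}P=(t\ell)(tQ). \tag{2}$$

Since $\ell(K)\ne0$, we have $0\in A$. The set $A$ is Galois-stable and contains a non-zero weight, whose conjugates have sum 0. Hence $|A|\geq3$, and $0$ is not a vertex of the convex hull $\operatorname{conv}A$.

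Let $L$ be the span of the $\ell_\alpha$ and $\widetilde N$ the span of the $E_\beta$. These are the spans of the orbits of $\ell$ and $E$, so they are rational. Let $W_0\subset W$ be the common kernel of the forms in $L$.

*Step 1: $\ell_\alpha(E_{-\alpha})\neq0$ for every non-zero $\alpha\in A$. In particular $-\alpha\in B$.*

The closure of the orbit of $[\ell]$ in $\mathbb P(L)$ is irreducible, of positive dimension, and not contained in a hyperplane. A general hyperplane section of such a variety spans that hyperplane [9, Proposition 18.10]. The ample cone is Zariski dense in $W$. We can therefore choose an ample class $x$ such that the forms $t\ell$ vanishing at $x$ span
$$\{\mu\in L:\mu(x)=0\}.$$
This space is the annihilator of $W_0+\mathbb Cx$.

When $(t\ell)(x)=0$, differentiating (2) at $x$ gives
$$k(k-1)\,H_x(tE,\cdot)=(tQ)(x)\;t\ell .$$
The coefficient $(tQ)(x)$ is non-zero because $H_x$ is non-degenerate. So these vectors $tE$ span the $H_x$-orthogonal of $W_0+\mathbb Cx$. By Theorem 2.1, this orthogonal is a complement of $W_0+\mathbb Cx$. Thus $\widetilde N+W_0+\mathbb Cx=W$.

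Consequently the forms in $L$ which vanish on $\widetilde N$ make up a space of dimension at most 1. This space is rational and $T$-stable, so it has weight 0. It cannot contain $\ell_\alpha$ for $\alpha\neq0$, which proves Step 1.

*Step 2: every vertex $\beta$ of $\operatorname{conv}B$ belongs to $-A$.*

The map $v\mapsto\partial_vP$ is injective and equivariant, and the polynomial ring is a domain. Comparing extreme weights in (1) gives
$$\operatorname{conv}B=\operatorname{conv}A+\operatorname{conv}C. \tag{3}$$
It also gives $F:=\partial_{E_\beta}P=\ell_\alpha Q_\gamma$ for some vertices $\alpha,\gamma$. In particular $\alpha\ne0$.

Suppose that $\beta\notin-A$. Then $(t\ell)(E_\beta)=0$ for every $t$. Differentiating (2) along $E_\beta$ shows that $t\ell$ divides $\partial_{tE}F$.

Write $F=\ell_\alpha^mR$ with $m\ge1$ and $\ell_\alpha\nmid R$. As $t\ell$ is not proportional to $\ell_\alpha$, it divides
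$$m\,\ell_\alpha(tE)\,R+\ell_\alpha\,\partial_{tE}R .$$
By Step 1, $\ell_\alpha(tE)\ne0$. Hence $R$ vanishes on $\ker\ell_\alpha\cap\ker(t\ell)$ for all $t$. Since $|A|\ge3$, these are infinitely many distinct hyperplanes of $\ker\ell_\alpha$. This contradicts $\ell_\alpha\nmid R$.

*Step 3: $Q$ is invariant.*

By Step 2 and (3), we have $\operatorname{conv}A+\operatorname{conv}C\subset-\operatorname{conv}A$. Comparing widths in each direction shows that $C$ is a single point. As $Q$ is rational, its weight is 0.

It follows that $A=B$ and $\partial_{E_\alpha}P=\ell_\alpha Q$ for all $\alpha\in A$. We obtain a rational equivariant isomorphism $\theta:\widetilde N\to L$ defined by
$$\partial_vP=\theta(v)\,Q. \tag{4}$$

*Step 4: the form $b(v,w):=\theta(v)(w)$ on $\widetilde N$ is symmetric.*

Put $a(v,w):=b(v,w)-b(w,v)$. The identity $\partial_w\partial_vP=\partial_v\partial_wP$ reads
$$a(v,w)\,Q=\theta(w)\,\partial_vQ-\theta(v)\,\partial_wQ. \tag{5}$$
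Multiply by $\theta(u)$ and sum over the cyclic permutations of $u,v,w$. The right-hand sides cancel, so
$$a(v,w)\theta(u)+a(w,u)\theta(v)+a(u,v)\theta(w)=0.$$
Since $\theta$ is injective and $\dim\widetilde N\geq3$, this forces $a=0$.

*Step 5: conclusion.*

Let $N$ be the span of the $E_\alpha$ with $\alpha\ne0$. Let $W_1$ be the common kernel of the $\ell_\alpha$ with $\alpha\neq0$. Both are rational and $T$-stable. By Step 1, $b$ is non-degenerate on $N$. Hence $W=N\oplus W_1$.

Let $x$ be ample, and let $v\in N$ be real and non-zero with $\theta(v)(x)=0$. By (4), $\int v\,x^{k-1}=0$ and
$$k(k-1)H_x(v,v)=b(v,v)\,Q(x).$$
Theorem 2.1 gives $b(v,v)<0$. So $b$ is negative definite on a real subspace of $N$ of codimension at most 1, which proves (a).

By (4), the linear vector fields $\theta(v)\partial_w-\theta(w)\partial_v$, for $v,w\in N$, kill $P$. They span the Lie algebra of $SO(N,b)\times\{\mathrm{id}_{W_1}\}$, so this group preserves $P$. The connected group $T|_N$ lies in $SO(N,b)$. Therefore $T'$ preserves $P$.

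The torus $T'$ is a quotient of $T$ and fixes $K\in W_1$, so it is admissible. It fixes $\ell_\alpha$ for $\alpha\ne0$, since these forms vanish on $W_1$. It fixes $\ell_0$, which is $T$-invariant and vanishes on $N$. This proves (b). □

We will also need to control unipotent parts.

**Lemma 3.4.** *Under the hypothesis of Proposition 3.3, let $U\subset GL(W)$ be a unipotent algebraic group which preserves $P$ and commutes with $T$. Then $U$ fixes $Q$.*

*Proof —* Keep the notation above and fix $\alpha\in A\setminus\{0\}$. By (4) and (5), the vector field
$$X:=\ell_0\,\partial_{E_{-\alpha}}-\ell_{-\alpha}\,\partial_{E_0}$$
kills $P$ and $Q$. For $u\in U$, Step 1 allows us to write
$$uE_\alpha=sE_\alpha+w,\qquad u\ell_\alpha=s'\ell_\alpha+\mu,$$
where $w$ and $\mu$ have weight $\alpha$ and $\ell_{-\alpha}(w)=\mu(E_{-\alpha})=0$. We take $u$ in the dense open set where $s'\ne0$.

For reasons of weight, $\ell_0(w)=\mu(E_0)=0$. So $X$ commutes with $\partial_w$ and kills $\mu$. Hence $X$ kills $R:=\partial_wP-(s/s')\mu Q$. Applying $u$ to $\partial_{E_\alpha}P=\ell_\alpha Q$ gives
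$$(u\ell_\alpha)(uQ)=(s/s')(u\ell_\alpha)\,Q+R .$$
Thus $u\ell_\alpha$ divides $R$.

If $R\neq0$, the equation $XR=0$ forces $u\ell_\alpha$ to divide $X(u\ell_\alpha)=s'\ell_\alpha(E_{-\alpha})\,\ell_0$. This is impossible, as these two non-zero forms have different weights. So $R=0$, and $U$ preserves the line $\mathbb CQ$. Being unipotent, it fixes $Q$. □

## 4. Automorphisms of blow-ups

**Theorem 4.1.** *Let $V$ be a blow-up of a compact Kähler manifold $V_0$ with all centres of codimension at least 3. Then a subgroup of finite index of $\mathrm{Aut}(V)$ descends to $V_0$. If $V_0$ is Fano, $\mathrm{Aut}(V)$ has finitely many components and every automorphism has zero entropy.*

*Proof —* Apply Proposition 3.1 to each blow-up in turn. The resulting subgroup fixes the classes of all the exceptional divisors.

By Lieberman [13, Proposition 2.2], the stabiliser of a Kähler class in the automorphism group has finitely many components. If $V_0$ is Fano, $\mathrm{Aut}(V_0)$ fixes $-K_{V_0}$, so it acts on $H^{1,1}(V_0)$ through a finite group. Hence $\mathrm{Aut}(V)$ acts on $H^{1,1}(V)$ through a finite group. It therefore fixes a Kähler class, and Lieberman's result applies again. □

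**Proposition 4.2.** *Let $V$ be a blow-up of a Fano manifold and let $T$ be admissible. Let $W^\circ$ be the sum of the weight spaces of non-zero weight. Then $W^\circ$ is a direct sum of rational $T$-stable subspaces, each carrying a non-degenerate invariant rational quadratic form with at most one positive square.*

*Proof —* We use induction on the number of blow-ups. If $V$ is Fano, put $x=-K$. The form $H_x$ and the linear form $v\mapsto\int v\,x^{k-1}$ are $T$-invariant. The latter vanishes on $W^\circ$, so $H_x$ is negative definite there.

Otherwise, consider the last blow-up $V\to V'$. If $T$ preserves $\mathbb C\ell$, Lemma 3.2 shows that $W^\circ\subset W'$, and the induction hypothesis applies. If not, Proposition 3.3 gives $W^\circ=N\oplus W_1^\circ$. Here $W_1^\circ$ is the sum of the non-zero weight spaces of $T'$, and $T$ acts on it through $T'$. Since $T'$ fixes $\ell$, the preceding case applies to $W_1^\circ$. □

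**Theorem 4.3.** *Let $V$ be a blow-up of a Fano manifold of dimension $k$. Every commutative group of automorphisms of positive entropy is free of rank at most $k/2$. If $f$ has positive entropy, then $d_1(f)=d_{k-1}(f)$, and a power of this number is a Salem number or a quadratic unit.*

*Proof —* Here $H^{2,0}(V)=0$, so $W=H^{1,1}(V,\mathbb C)$. Let $\mathcal G$ be a commutative group of positive entropy. It is free of finite rank $r$ by [6]. We may assume that $r\geq1$ and that its closure is $T\times U$ as in Lemma 2.4.

Each weight $\chi$ of $W$ defines a homomorphism $\tau=\log|\chi|:\mathcal G\to\mathbb R$. Let $\Lambda$ be the finite set of these homomorphisms. Proposition 4.2 shows that $\Lambda=-\Lambda$.

The map $g\mapsto(\tau(g))_{\tau\in\Lambda}$ is injective because $\mathcal G$ has positive entropy. Its image is discrete, since there are only finitely many monic integral polynomials of given degree with bounded roots. Hence $\Lambda$ spans the $r$-dimensional space $\mathrm{Hom}(\mathcal G,\mathbb R)$. Its convex hull is centrally symmetric, so it has at least $2r$ vertices.

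Given a vertex $\tau$, choose $g\in\mathcal G$ with $\tau(g)>\tau'(g)$ for every other $\tau'\in\Lambda$. Then $d_1(g)=e^{\tau(g)}>1$. The nef eigenclass given by Lemma 2.2(a) must have character $\tau$. We thus have at least $2r$ nef eigenclasses with distinct characters, and Corollary 2.3 gives $2r\le k$.

For the second assertion, replace $f$ by an iterate as in Lemma 2.4. By Proposition 4.2, the spectrum of $f^*$ is stable under inversion. So $d_1(f)=d_1(f^{-1})=d_{k-1}(f)$.

The number $\lambda=d_1(f)$ is an eigenvalue of the semisimple part of $f^*$ on one of the rational summands of Proposition 4.2. All its conjugates are eigenvalues on that summand. An isometry of a non-degenerate real form with at most one positive square has at most two eigenvalues off the unit circle, and they are inverse to each other. Since $\lambda$ is a unit, its conjugates are $\lambda$, $\lambda^{-1}$ and possibly numbers of modulus 1. □

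**Theorem 4.4.** *Let $V$ be a blow-up of a projective manifold $V_0$ of dimension $k$, and let $f\in\mathrm{Aut}(V)$ have positive entropy. Then at least one of the following holds:*

*(i) an iterate of $f$ descends to $V_0$;*

*(ii) an iterate of $f$ is imprimitive;*

*(iii) $k$ is even and $d_p(f)=d_1(f)^{\min(p,\,k-p)}$ for all $p$.*

*Proof —* Conditions (ii) and (iii) are birationally invariant and unchanged by iteration. By induction on the number of blow-ups, we may assume that no iterate descends through the last one, $V\to V'$. Assume also that (ii) fails. Replace $f$ by an iterate whose closure is $T\times U$ as in Lemma 2.4.

The divisors $E_n:=f^n(E)$ are pairwise distinct. Otherwise an iterate would fix $\partial_EP$ and permute its linear factors. A further iterate would then preserve $\ker\ell$ and descend.

We first show that $M:=\sum_{|i|\le n_0}E_i$ is big for some $n_0$. The Albanese map contracts every $E_n$, so it is not generically finite. It is equivariant and (ii) fails, so it is constant. A numerical relation among the $E_n$ therefore gives a non-constant rational function whose divisor is supported on $\bigcup E_n$.

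The field generated by all such functions is $f$-invariant. If its transcendence degree were less than $k$, its algebraic closure in $\mathbb C(V)$ would define an invariant fibration. So there are $k$ algebraically independent functions with poles on finitely many $E_n$. This proves the claim.

Take $\omega$ ample and put $x_n:=f^{n*}\omega$. We write $\lesssim$ for inequalities up to positive constants independent of $n\in\mathbb Z$. For $|i|\le n_0$,
$$\int E_i\,x_n^{k-1}=\int E\,x_{n+i}^{k-1}\lesssim\int E\,x_n^{k-1},$$
because a fixed multiple of $\omega$ dominates $x_i$ in the ample cone. Since $M$ is big,
$$\|x_{-n}\|=\int\omega\,x_n^{k-1}\lesssim\int E\,x_n^{k-1}=\int (f^{-n})^*E\cdot\omega^{k-1}. \tag{6}$$

The left-hand side grows exponentially, so $T$ does not fix $E$. By Lemma 3.2, Proposition 3.3 and Lemma 3.4, the polynomial $Q$ is invariant under $f^*$. Thus (1) and (6) give
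$$\|x_{-n}\|\lesssim\ell(x_n)\lesssim\|x_n\|\qquad(n\in\mathbb Z).$$
Exchanging $n$ and $-n$, we obtain $d_1(f)=d_1(f^{-1})=:\lambda$ and $\|x_n\|\lesssim\ell(x_n)$.

So $\ell$ is positive on the non-zero elements of the closed convex cone generated by the $x_n$. This cone is salient and invariant under $f^{\pm1}$. By the Perron–Frobenius theorem for cones [3], it contains nef classes $c_\pm$ with
$$f^*c_\pm=\lambda^{\pm1}c_\pm,\qquad\ell(c_\pm)>0 .$$
Let $\nu_\pm$ be the largest integers with $c_\pm^{\nu_\pm}\neq0$.

Suppose that $j:=k-1-\nu_+-\nu_-\geq0$. By Corollary 2.3, $\Theta:=c_+^{\nu_+}c_-^{\nu_-}$ is non-zero. As $M$ is big, $\int E_i\,\Theta\,\omega^j>0$ for some $i$. Pull back by $f^i$, using that $\Theta$ is an eigenvector and that a multiple of $\omega$ dominates $x_i$. We get $\int E\,\Theta\,\omega^j>0$.

Hence the homogeneous part of highest degree of the polynomial
$$(s,t)\longmapsto\int E\,(\omega+sc_++tc_-)^{k-1}$$
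is a non-zero multiple of the monomial $s^{\nu_+}t^{\nu_-}$. By (1), it is divisible by $\ell(c_+)s+\ell(c_-)t$. This is impossible, since both coefficients are non-zero.

Therefore $\nu_++\nu_-\ge k$. Choose $a\le\nu_+$ and $b\le\nu_-$ with $a+b=k$. By Corollary 2.3, $c_+^ac_-^b$ is a non-zero class in $H^{k,k}$. It is invariant, so $a=b=k/2$. For $p\le k/2$, the non-zero eigenvectors $c_\pm^p$ give $d_p(f^{\pm1})\ge\lambda^p$. The reverse inequalities always hold, and (iii) follows. □

If $V_0$ is Fano, case (i) cannot occur. Theorems 4.1, 4.3 and 4.4 therefore prove assertions 2–4 of the main theorem. For assertion 1 we use elementary transformations of projective bundles.

**Lemma 4.5.** *Let $n\ge2$. Let $p_1,\dots,p_n\in\mathbb P^n$ be linearly independent and let $t_1,\dots,t_n\in\mathbb P^1$ be distinct. The blow-up of $\mathbb P^n\times\mathbb P^1$ at the points $(p_i,t_i)$ is a blow-up of $\mathbb P^{n+1}$ with $n+1$ centres of codimension 2.*

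*Proof —* Choose a basis $e_0,\dots,e_n$ with $p_i=[e_i]$ for $i\geq1$, and put $D:=t_1+\dots+t_n$. On $\mathbb P^1$, consider
$$\mathcal E:=\mathcal O(-D)\,e_0\oplus\bigoplus_{i=1}^n\mathcal O(-D+t_i)\,e_i\ \subset\ \mathcal O^{n+1}.$$
Up to a twist, $\mathcal E$ is $\mathcal O(-1)\oplus\mathcal O^n$. Its bundle of lines $\mathbb P(\mathcal E)$ is therefore the blow-up of $\mathbb P^{n+1}$ along a linear subspace of codimension 2.

The inclusion defines a birational map $\mathbb P(\mathcal E)\dashrightarrow\mathbb P^n\times\mathbb P^1$, which is an isomorphism outside the fibres over the $t_i$. Let $t$ be a local coordinate vanishing at $t_i$. In homogeneous fibre coordinates, the map and its inverse are
$$x_i=y_i,\quad x_j=ty_j\ \ (j\ne i),\qquad\text{and}\qquad y_i=tx_i,\quad y_j=x_j\ \ (j\neq i).$$

The base ideal of the first map defines the smooth subvariety $\{t=y_i=0\}$, of codimension 2. The base ideal of the second defines the reduced point $(p_i,t_i)$. The closure of the graph is the blow-up of the base ideal on either side, which proves the lemma. □

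**Theorem 4.6.** *For every $k\geq2$ there is a blow-up of $\mathbb P^k$, with centres of codimension 2, having an automorphism of positive entropy whose periodic points are Zariski dense.*

*Proof —* For $k=2$, McMullen [14] constructs automorphisms of positive entropy on the plane blown up at ten points. The periodic points of any automorphism of positive entropy of a projective surface are Zariski dense, by Xie [18].

Suppose that $\sigma:Y\to\mathbb P^n$ and $f\in\mathrm{Aut}(Y)$ have the required properties. By density, we can choose periodic points $y_1,\dots,y_n$ outside the exceptional locus of $\sigma$ whose images $p_i$ are linearly independent. Replace $f$ by an iterate fixing them.

Choose distinct $t_1,\dots,t_n\in\mathbb P^1$, and let $V$ be the blow-up of $Y\times\mathbb P^1$ at the points $(y_i,t_i)$. The automorphism $f\times\mathrm{id}$ fixes these points, so it lifts to $V$. The lift has positive entropy and dense periodic points.

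The map $\sigma\times\mathrm{id}$ is a sequence of blow-ups with smooth centres of codimension 2, none of which meets a point above $(p_i,t_i)$. Blow-ups with disjoint centres commute. So $V$ is a blow-up, with centres of codimension 2, of the manifold in Lemma 4.5. Hence it is such a blow-up of $\mathbb P^{n+1}$. □

For $k=3$, this construction blows up three lines of $\mathbb P^3$ in succession, and then ten smooth rational curves.

**Example 4.7.** Let $S$ be a blow-up of $\mathbb P^2$ with an automorphism $f$ of positive entropy, and put $r=\lfloor k/2\rfloor$. Then $S^r\times\mathbb P^{k-2r}$ is a blow-up of the Fano manifold $(\mathbb P^2)^r\times\mathbb P^{k-2r}$. Letting $f$ act on each surface factor separately gives a commutative group of positive entropy of rank $r$. So the bound of Theorem 4.3 is optimal in every dimension.

**Remark 4.8.** For blow-ups of $\mathbb P^3$, the maximal rank is exactly 1. We do not know whether rank 2 occurs on a blow-up of $\mathbb P^k$ for some $k\ge4$. Nor do we know whether, in even dimension $k\ge4$, a blow-up of $\mathbb P^k$ can have an automorphism of positive entropy all of whose iterates are primitive. Its dynamical degrees would be those of case (iii) of Theorem 4.4.
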